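# Jets, foliations and rational connectedness in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that projective globally $F$-regular varieties and smooth Fano complete intersections are rationally connected in every characteristic $p>0$. We prove that every smooth hypersurface of degree $d$ in $\mathbb P^N$ with $N\ge d^2-d+2$ is separably rationally connected, with no condition on $p$, and give a similar bound for complete intersections. We also prove that every Fano Fermat hypersurface of degree $p^a+1$ is separably rationally connected. The main tool is a substitute for generic smoothness: families of rational curves with almost generic jets have asymptotically the expected dimension, even when they are inseparable.

## 1. Introduction

We work over an algebraically closed field $\Bbbk$ of characteristic $p>0$. A projective variety $X$ is *rationally chain connected* if two general points are joined by a chain of rational curves. It is *rationally connected* (RC) if a family of irreducible rational curves joins two general points. A smooth $X$ is *separably rationally connected* (SRC) if $f^*T_X$ is ample for some $f:\mathbb P^1\to X$.

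For smooth varieties in characteristic zero these notions agree, because gluing and smoothing arguments can be started by generic smoothness. Shen [Sh1] used foliations to compare them in characteristic $p$, assuming that free rational curves exist. The main difficulty is to proceed without that assumption.

### Previous results

- Smooth Fano varieties are rationally chain connected (Campana; Kollár–Miyaoka–Mori; see [Ko, V.2]). They need not contain any free rational curve (Waldron–Witaszek [WW]).
- Projective globally $F$-regular varieties are rationally *chain* connected (Jovinelly–Lehmann–Riedl [JLR]). The proof degenerates higher genus curves with ample restricted tangent bundle.
- A *general* Fano complete intersection is SRC (Zhu [Zhu], Chen–Zhu [CZ]). Whether *every* smooth Fano hypersurface is SRC is a well-known open question [LT, BMR]. There are positive results when $p$ exceeds the degree [STZ, ST]. In all characteristics it is known for cubics, and for quartics in $\mathbb P^N$ with $N\ge12$ [BMR]. I know of no earlier result covering all smooth hypersurfaces of a given degree $d\ge5$ and large dimension in all characteristics.
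- The standard test case is the Fermat hypersurface of degree $q+1$ in $\mathbb P^{q+1}$, where $q=p^a$, studied by Shen [Sh2]. Cheng [Ch] showed that its free curves have degree at least $q^{3/2}-q$, and noted that none was known for $q\ge5$.

### New results

**Theorem A.** *Let $X$ be a projective variety of positive dimension. Assume one of the following.*

1. *There is a map $\varphi:C\to X^{\rm sm}$ from a smooth projective curve with $\varphi^*T_X$ ample.*
2. *$X$ is smooth and $\mu_{\min}(T_X)>0$ for some ample polarization.*

*Then $X$ is rationally connected. More precisely, for all $k$ and $l$, there is a family of rational curves realizing general $k$-jets at $l$ general points of $X$.*

**Corollary B.** *Every projective globally $F$-regular variety, and every smooth Fano complete intersection in projective space, is rationally connected.*

**Theorem C.** *Let $X\subset\mathbb P^N$ be a smooth complete intersection of type $(d_1,\dots,d_c)$, and put $D=\sum(d_i-1)$. If $\dim X\ge D^2+D+1$, then $X$ is SRC. In particular, every smooth hypersurface of degree $d$ in $\mathbb P^N$ with $N\ge d^2-d+2$ is SRC.*

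**Theorem D.** *Let $q$ be a power of $p$. The Fermat hypersurface of degree $q+1$ in $\mathbb P^N$ is SRC for every $N\ge q+1$, that is, whenever it is Fano.*

We do not prove that every smooth Fano complete intersection is SRC. That question remains open.

### Method

Section 3 constructs large families of rational curves with almost generic jets. Dong–Gao–Guo–Sun–Wu–Xie [DGG] and Chen–Tseng [CT] produced rational curves from weighted jets in a twisted affine cone, using the harmonic sum familiar from Demailly's work [Dem]. We use this idea, but follow a height along a whole chain of subvarieties, in the style of Zhang's successive minima [Zha]. This controls both the dimension of the resulting family and its jets.

Section 4 proves the dimension bound, Theorem 4.1. It iterates quotients by foliations, as in [Sh1], and alternates them with Weil restrictions. A Bézout estimate shows that boundedly many steps remove almost all the inseparability. Sections 5 and 6 deduce Theorems C and D.

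## 2. Preliminaries

### Jets of families

A *family* on a projective variety $X$ is an irreducible component $M$ of $\operatorname{Hom}(\mathbb P^1,X)$, with its reduced structure. It is invariant under translations of the affine coordinate $t$. If $X$ is smooth, then $\dim M\ge -K_X\cdot f+\dim X$ for $f\in M$ [Ko, II.1].

The *$k$-jet* of $f$ at $a$ is its restriction modulo $(t-a)^k$. Let $j_M(k)$ be the dimension of the set of $k$-jets at $0$ of members of $M$. It equals the transcendence degree of the $k$-jet of the generic member.

**Lemma 2.1.** *For general $a_1,\dots,a_l$, the tuple of $k_i$-jets at $a_i$ of members of $M$ varies in dimension at least $j_M(\sum k_i)$. In particular $j_M$ is subadditive.*

*Proof.* Reduce the affine coordinates of $f$ modulo $\prod(t-a_i)^{k_i}$. The coefficients of the remainders define a rational map on $M\times\mathbb A^l$, regular at the generic point of $M\times\{0\}$. By upper semicontinuity of fibre dimension, the image of a general slice $M\times\{a\}$ has dimension at least that of $M\times\{0\}$. For distinct $a_i$, the remainders are equivalent to the tuple of jets. By translation invariance, that tuple varies in dimension at most $\sum j_M(k_i)$. ∎

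Consider a sequence of families $M_\nu$ and real numbers $m_\nu\to\infty$, where the curves in $M_\nu$ have degree $O(m_\nu)$. We usually omit the index $\nu$.

**Definition 2.2.** The sequence has *jet rank at least $\rho$* if for every $\eta>0$ there is $\theta>0$ such that, for all large $\nu$, some $k\ge\theta m$ satisfies $j_M(k)\ge(\rho-\eta)k$.

Subadditivity gives $j_M(k')/k'\ge j_M(k)/(k+k')$. The definition is therefore equivalent to the following: for every $\eta>0$ there is $\theta>0$ such that, for large $\nu$,
$$j_M(k)\ge(\rho-\eta)k\qquad\text{for all }k\le\theta m. \tag{2.1}$$

### Positivity

Let $B$ be a smooth projective variety with an ample polarization, which defines degrees and slopes. Call a vector bundle on $B$ *positive* if it has a filtration whose quotients are torsion-free and strongly semistable of positive slope. We use three standard facts.

- Tensor products of strongly semistable sheaves are strongly semistable modulo torsion [La, Theorem 6.1].
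- Some Frobenius pullback of any bundle has strongly semistable Harder–Narasimhan quotients [La, Theorem 2.7]. So an ample bundle on a curve becomes positive after a Frobenius pullback.
- If $\mu_{\max}(\Omega_B)\le0$, then semistable sheaves on $B$ are strongly semistable [MR, Theorem 2.1]. In that case $\mu_{\min}>0$ implies positivity.

Let $X\subset\mathbb P^N$ be a smooth complete intersection of dimension $n$, defined by $F_1,\dots,F_c$. Put $V=\Bbbk^{N+1}$ and
$$E=\ker\big(\nabla F:V\otimes\mathcal O_X(1)\to\textstyle\bigoplus\mathcal O_X(d_i)\big).$$
There is an exact sequence $0\to\mathcal O_X\to E\to T_X\to0$. The bundle $E$ has rank $r=n+1$ and determinant $\omega_X^{-1}=\mathcal O(\iota)$, where $\iota=r-D$.

**Lemma 2.3.** *If $n\ge3$ and $\iota>0$, then $\mu_{\min}(T_X)>0$ and $\mu_{\min}(E)>0$. Hence both bundles are positive.*

*Proof.* We have $\operatorname{Pic}X=\mathbb Z\cdot\mathcal O(1)$. Also $H^0(\Omega^i_X)=0$ for $0<i<n$ [De], and for $i=n$ because $X$ is Fano. Taking determinants shows that every nonzero subsheaf of $\Omega_X$ has negative degree.

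Let $G\subset E^\vee$ be a nonzero saturated subsheaf of degree $\ge0$. The sequence $0\to\Omega_X\to E^\vee\to\mathcal O_X\to0$ forces $G\cap\Omega_X=0$ and $G\cong\mathcal O_X$. But $E^\vee$ is the cokernel of $\bigoplus\mathcal O(-d_i)\to\mathcal O(-1)^{N+1}$, and $H^1(\mathcal O_X(-d_i))=0$. Thus $H^0(E^\vee)=0$, a contradiction. ∎

## 3. Curves with almost generic jets

Let $B$ be as above and let $K=\Bbbk(B)$. We are given the following data.

- Line bundles $A_1,\dots,A_b$ on $B$ of degrees $h_\alpha>0$.
- A closed subscheme $\mathcal W$ of the total space of $\bigoplus A_\alpha$, and a section $\sigma$ along which $\mathcal W\to B$ is smooth.
- A smooth $B$-morphism $\pi$ from a neighbourhood of $\sigma$ to a smooth $B$-scheme $\mathcal W'$.

We assume that $\sigma^*T_{\mathcal W/\mathcal W'}$ is trivial, possibly zero, and that $(\pi\sigma)^*T_{\mathcal W'/B}$ is positive, of rank $n$ and degree $\kappa$. Trivializing the $A_\alpha$ over $K$ gives $\mathcal W_K\subset\mathbb A^b_K$.

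**Proposition 3.1.** *Fix $\varepsilon>0$. There are real numbers $m\to\infty$ and, for each of them, a field $\Omega\supset K$ and a polynomial map $\gamma=(\gamma_\alpha):\mathbb A^1_\Omega\to\mathcal W_K$ with $\gamma(0)=\sigma$, such that:*

(a) *$\deg\gamma_\alpha\le h_\alpha m$.*

(b) *The coefficients of $\gamma$ have transcendence degree at least $(\kappa-\varepsilon)m$ over $K$.*

(c) *For every $\eta>0$ there is $\theta>0$ such that, for all large $m$ and some $k\ge\theta m$, the $k$-jet of $\pi\gamma$ at $0$ has transcendence degree at least $(n-\eta)k$ over $K$.*

*Proof.* Fix a large integer $J$. Let $\mathcal J=\operatorname{Spec}_B\mathcal A$ parametrize arcs modulo $t^{J+1}$ in the fibres of $\mathcal W\to B$, based at $\sigma$. Rescaling $t$ gives a grading $\mathcal A=\bigoplus\mathcal A_w$. Let $n'$ be the relative dimension of $\mathcal W$ along $\sigma$. Locally $\mathcal A$ is a polynomial ring with $n'$ variables in each of the weights $1,\dots,J$.

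**Step 1: a height.** For a finitely generated graded $\mathcal A$-module $\mathcal M$, put
$$\mathrm{Rk}_{\mathcal M}=\sum_w\operatorname{rank}(\mathcal M_w)z^w,\qquad \mathrm{Dg}_{\mathcal M}=\sum_w\deg(\mathcal M_w)z^w .$$
Both series are additive in exact sequences. By noetherian induction, $\mathcal M$ has a finite filtration whose quotients are coordinate rings of integral closed subcones of $\mathcal J$, shifted and twisted by line bundles on $B$.

Let $Z=\operatorname{Spec}\mathcal B$ be an integral subcone, and put $N=\dim Z-\dim B$. We claim that the limits
$$e(Z)=\lim_{z\to1^-}(1-z)^N\,\mathrm{Rk}_{\mathcal B},\qquad d(Z)=\lim_{z\to1^-}(1-z)^{N+1}\,\mathrm{Dg}_{\mathcal B}$$
exist, and that $e(Z)>0$ if $Z$ dominates $B$. Granting this, shifts and twists do not change the limits.

If $Z$ does not dominate $B$, then $\mathrm{Rk}=0$. The series $\mathrm{Dg}$ is either zero or a positive multiple of the Hilbert series of a graded algebra of dimension $N+1$. So $d(Z)\ge0$.

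If $Z$ dominates $B$ and $N=0$, then $\mathcal B=\mathcal O_B$. If $N>0$, take a nonzero section $s$ of $\mathcal B_w\otimes A$, with $w>0$ and $A$ a line bundle. Then
$$\mathrm{Rk}_{\mathcal B/s}=(1-z^w)\mathrm{Rk}_{\mathcal B},\qquad \mathrm{Dg}_{\mathcal B/s}=(1-z^w)\mathrm{Dg}_{\mathcal B}+(\deg A)z^w\mathrm{Rk}_{\mathcal B}.$$
The claim follows by induction on $N$. Moreover, if $Z_i$ are the components of $\{s=0\}$, repeated according to multiplicity, then
$$w\,e(Z)=\sum e(Z_i),\qquad w\,d(Z)+(\deg A)\,e(Z)=\sum d(Z_i).$$

For $Z$ dominating $B$, define $h(Z)=-d(Z)/e(Z)$. Components not dominating $B$ have $e=0$ and $d\ge0$. Averaging therefore shows that some component $Z'$ of $\{s=0\}$ dominates $B$ and satisfies
$$h(Z')\ge h(Z)-\frac{\deg A}{w}. \tag{3.1}$$

**Step 2: an upper bound.** Outside codimension two, $\sigma^*\Omega_{\mathcal W/B}$ has an increasing filtration by subbundles with strongly semistable quotients $G_a$ of slopes $-\mu_a$. We choose it so that the last quotient is the trivial bundle $\sigma^*\Omega_{\mathcal W/\mathcal W'}$. The other quotients come from $\mathcal W'$ and have $\mu_a>0$.

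Choose local relative coordinates, centred at $\sigma$ and adapted to this filtration. Take those belonging to quotients with $\mu_a>0$ to be pulled back from $\mathcal W'$. The coefficient of $t^i$ in a coordinate belonging to $G_a$ is a variable $v$ of $\mathcal A$. Put $w(v)=i$ and $\mu(v)=\mu_a$. Extend $\mu$ additively to monomials.

The *type* of a monomial records its number $n_{i,a}$ of factors of each kind $(i,a)$. Order types lexicographically, giving priority to larger $i$ and then to larger $a$. A change of adapted coordinates acts linearly on the variables of kind $(i,a)$, modulo variables of kind $(i,a')$ with $a'<a$ and polynomials in variables of smaller weight. Thus types define a global filtration of $\mathcal A_w$, with quotients
$$\bigotimes_{i,a}\operatorname{Sym}^{n_{i,a}}G_a .$$
By the tensor product theorem, any rank $R$ quotient of this sheaf has degree at least $-R\sum n_{i,a}\mu_a$.

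Let $Z=\operatorname{Spec}\mathcal B$ dominate $B$. Over $K$, refine the order on types to a monomial order. Call a monomial *standard* if it is not the leading monomial of an element of the ideal of $Z_K$. In the induced filtration of $\mathcal B_w$, the quotient of a given type has rank equal to the number of standard monomials of that type. Hence
$$-\deg\mathcal B_w\le\sum_{\mathfrak m\text{ standard of weight }w}\mu(\mathfrak m).$$

The complement of a monomial ideal is a finite disjoint union of sets $\mathfrak m_0\cdot\{\text{monomials in }S\}$, where $S$ is a set of variables. Each such $S$ is algebraically independent on $Z_K$, so $|S|\le N$. One piece contributes $z^{w(\mathfrak m_0)}\prod_{v\in S}(1-z^{w(v)})^{-1}$ to $\mathrm{Rk}$. Its contribution to the bound for $-\mathrm{Dg}$ is the same series multiplied by
$$\mu(\mathfrak m_0)+\sum_{v\in S}\frac{\mu(v)z^{w(v)}}{1-z^{w(v)}}.$$
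Letting $z\to1$, we find a set $S$ of $N$ variables, algebraically independent on $Z_K$, such that
$$h(Z)\le\sum_{v\in S}\frac{\mu(v)}{w(v)}. \tag{3.2}$$
In particular $h(Z)\le\kappa(1+\log N)$ for $N\ge1$. For $Z=\mathcal J$ the same computation is an equality:
$$h(\mathcal J)=\sum_{\text{all }v}\frac{\mu(v)}{w(v)}=\kappa\sum_{i=1}^J\frac1i\ge\kappa\log J. \tag{3.3}$$

**Step 3: a chain of subcones.** For $1\le i\le J$, the coefficient of $t^i$ in the $\alpha$-th ambient coordinate is a global section $s_{\alpha,i}$ of $\mathcal A_i\otimes A_\alpha$. Call $h_\alpha/i$ its *cost*. These sections generate $\mathcal A_K$.

Start with $Z_{n'J}=\mathcal J$. Given $Z_N$ with $N\ge1$, let $\lambda_N$ be the least cost of a section $s_{\alpha,i}$ that is nonzero on $Z_N$. By (3.1), choose $Z_{N-1}\subset Z_N$ dominating $B$ with
$$h(Z_{N-1})\ge h(Z_N)-\lambda_N .$$
On $Z_N$ we have $s_{\alpha,i}=0$ for $i>h_\alpha/\lambda_N$. Counting the remaining coordinates gives $\lambda_N\le c_1/N$, where $c_1=\sum h_\alpha$.

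Suppose $\mathcal W_K$ is defined by equations of degree at most $d_0$, and put $c_2=d_0\max h_\alpha$. Fix a large constant $\Lambda$, and take $J\ge\Lambda$. By (3.2) and (3.3),
$$\sum_{J/\Lambda<N\le n'J}\lambda_N\ge\kappa(\log\Lambda-1).$$
The terms with $\lambda_N<c_2/J$ contribute at most $n'c_2$. The sum of $1/N$ over the same range is at most $\log\Lambda+\log n'+1$. So if $\Lambda$ is large, independently of $J$, there is an $N$ with
$$N>J/\Lambda,\qquad\lambda_N\ge c_2/J,\qquad N\lambda_N\ge\kappa-\varepsilon .$$
Put $m=1/\lambda_N$. Then $J/(c_1\Lambda)\le m\le J/c_2$.

The generic point of $Z_N$ gives polynomials $\gamma_\alpha$ of degree at most $h_\alpha m$. They satisfy the equations of $\mathcal W_K$ modulo $t^{J+1}$. After substitution these equations have degree at most $c_2m\le J$ in $t$, so they hold exactly. This proves (a) and (b).

Finally,
$$h(Z_N)\ge h(\mathcal J)-\sum_{N'>N}c_1/N'\ge h(\mathcal J)-c_1\log(n'\Lambda).$$
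Take $S$ as in (3.2) for $Z_N$. Let $\omega(k)$ be the number of variables $v\notin S$ with $\mu(v)>0$ and $w(v)\le k$. Comparing (3.2) and (3.3) gives
$$\sum_{k<J}\frac{\omega(k)}{k(k+1)}\le\sum_{v\notin S,\ \mu(v)>0}\frac1{w(v)}\le c_3,$$
with $c_3$ independent of $J$. The harmonic series diverges. So for each $\eta>0$ there is $\theta>0$ such that, for large $J$, some $k\in[\theta J,J]$ has $\omega(k)\le\eta k$. The variables in $S$ with $\mu(v)>0$ and $w(v)\le k$ are algebraically independent functions of the $(k+1)$-jet of $\pi\gamma$. There are at least $(n-\eta)k$ of them. Letting $J\to\infty$ proves (c). ∎

**Proof of Theorem A.** By Section 2, there is a map $\varphi:B\to X^{\rm sm}$ with $\varphi^*T_X$ positive. In case (1), $B$ is a Frobenius cover of $C$. In case (2), $B=X$.

Embed $X$ in $\mathbb P^N$. Let $\mathcal W\subset V\otimes\varphi^*\mathcal O(1)$ be the twisted affine cone over $X$, with its tautological section. Let $\pi$ be the projection to $B\times X^{\rm sm}$, whose relative tangent bundle is trivial.

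Each $\gamma$ in Proposition 3.1 defines a map $\mathbb P^1_\Omega\to X$ of degree $O(m)$ sending $0$ into $X^{\rm sm}$. Choosing a family containing each of these maps, we obtain
$$\text{a sequence of families on }X\text{ of jet rank at least }n=\dim X. \tag{3.4}$$
Apply (2.1) with $\eta<1/(kl)$. For large $\nu$ it gives $j_M(kl)=nkl$. By Lemma 2.1, the map from $M$ to $l$-tuples of $k$-jets of $X^{\rm sm}$, taken at general parameters, is dominant. The case $k=1$, $l=2$ is rational connectedness. ∎

**Proof of Corollary B.** Let $X$ be projective and globally $F$-regular. By [JLR, Theorems 1.2 and 1.3], there is a finite purely inseparable cover $Y\to X$ such that $Y^{\rm sm}$ receives a smooth projective curve on which $T_Y$ is ample. Theorem A shows that $Y$ is RC, so $X$ is RC.

Smooth Fano complete intersections of dimension at most two are rational. For the others, use Lemma 2.3 and Theorem A(2). ∎

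## 4. A substitute for generic smoothness

Let $Y$ be a smooth projective variety of dimension $n$, and let $M$ be a family on $Y$. For its generic member $f$, write
$$f^*T_Y=\bigoplus\mathcal O(a_i),\qquad a_1\ge\dots\ge a_n .$$
Let $P_M:[0,n]\to\mathbb R$ be the piecewise linear function with $P_M(i)=a_1+\dots+a_i$. A subsheaf of rank $lx$ in $(f^*T_Y)^{\oplus l}$ has degree at most $lP_M(x)$.

**Theorem 4.1.** *Suppose a sequence of families on $Y$ has jet rank at least $\rho$. For every $\varepsilon>0$ and all large $\nu$,*
$$\dim M\le\max_{x\ge\rho-\varepsilon}P_M(x)+\varepsilon m .$$
*In particular, if $\rho=n$, then $\dim M\le-K_Y\cdot f+o(m)$.*

The last assertion follows from the first. Indeed, a fixed twist of $T_Y$ is globally generated, so $a_n\ge-O(m)$.

We use the standard description of quotients by foliations ([Ek]; compare [Sh1, Proposition 3.1]). Let $S$ be smooth over a base, and let $\mathcal K$ be a subbundle of its relative tangent bundle $T_S$, closed under brackets and $p$-th powers. Then $\bar S=S/\mathcal K$ is smooth over the base. Locally there are relative étale coordinates $(z,w)$ on $S$ with $\mathcal K=\langle\partial/\partial w\rangle$. For any such coordinates, $(z,w^p)$ are étale coordinates on $\bar S$, and $S\to\bar S$ is the base change of $(z,w)\mapsto(z,w^p)$. With $\mathrm{Fr}$ the absolute Frobenius, there is an exact sequence
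$$0\to T_S/\mathcal K\to T_{\bar S}|_S\to\mathrm{Fr}^*\mathcal K\to0, \tag{4.1}$$
whose first term is spanned by the $\partial/\partial z$.

*Proof of Theorem 4.1.* Replace $M$ by its smooth locus, which is still invariant under translations.

**Step 1: a tower of quotients.** Put $\mathsf F_i=\Bbbk(u^{p^i})$. Write $\operatorname{Res}$ for Weil restriction from $\mathsf F_i$ to $\mathsf F_{i+1}$. For schemes over $\mathbb P^1$, take it relative to $\mathbb P^1$. It preserves fibre products, smooth maps and étale maps [BLR, §7.6]. It also preserves open covers, since the field extension is purely inseparable.

Put $M_0=M_{\mathsf F_0}$ and $Y_0=Y_{\mathsf F_0}$. Inductively put $M_{i+1}=\operatorname{Res}M_i$ and $Y_{i+1}=\operatorname{Res}Y_i$. Geometrically, $M_i$ and $Y_i$ are the schemes of $p^i$-jets of $M$ and $Y$. So they are smooth and geometrically irreducible.

Let $\ell_i$ be the generic fibre of $M_i\times\mathbb P^1\to M_i$. We construct open sets $U_i\supset\ell_i$ and factorizations of the evaluation maps over $\mathbb P^1$,
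$$M_i\times\mathbb P^1\supset U_i\xrightarrow{\ h_i\ }S_i\xrightarrow{\ g_i\ }Y_i\times\mathbb P^1 .$$
Here $S_i$ is irreducible and smooth over $\mathbb P^1$, and $h_i$ and all its iterated Weil restrictions are flat. All tangent bundles in this proof are relative to $\mathbb P^1$. Start with $S_0=U_0=M_0\times\mathbb P^1$.

Given stage $i$, let $\mathcal K_i=\ker dg_i$. This sheaf is saturated and closed under brackets and $p$-th powers. Remove from $S_i$ the locus where it is not a subbundle, which has codimension at least two. Since $h_i$ is flat, the preimage of this locus misses $\ell_i$. The map $g_i$ now factors through $\bar S_i=S_i/\mathcal K_i$.

Define $S_{i+1}$ as the image of $\operatorname{Res}S_i\to\operatorname{Res}\bar S_i$. Put $u_i=u^{p^i}$. In coordinates $(z,w)$ as above, write $w=\sum_{a<p}u_i^aw_a$. Then
$$w^p=\sum_{a<p}u_i^{pa}w_a^p$$
has coefficients in $\mathsf F_{i+1}$. So $S_{i+1}$ is the smooth closed subscheme on which the components of each $w^p$ along $u_i,\dots,u_i^{p-1}$ vanish. Its étale coordinates are all the components of the $z$'s, together with the $w^p$'s themselves.

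The map $\operatorname{Res}S_i\to S_{i+1}$ is flat, and it remains flat after $j$ further Weil restrictions. To see this, note that the components of $w^p$ then become
$$\sum_{c<p}u_i^{p^{j+1}c}\,w_{a+p^jc}^{\,p}\qquad(0\le a<p^j).$$
These are nonconstant polynomials in disjoint sets of variables. Set $U_{i+1}=\operatorname{Res}U_i$, and let $h_{i+1}$ be the composite of $\operatorname{Res}h_i$ with $\operatorname{Res}S_i\to S_{i+1}$. Since $\ell_{i+1}\otimes\mathsf F_i$ maps to $\ell_i$, we have $\ell_{i+1}\subset U_{i+1}$. This completes the construction.

**Step 2: degrees.** Restrict all bundles to the generic lines $\ell_i$. Let
$$\varpi:\ell_{i+1}\otimes_{\mathsf F_{i+1}}\mathsf F_i\to\ell_{i+1}$$
be the projection. It is a constant field extension of degree $p$. The tangent bundle of $\operatorname{Res}\bar S_i$ is $\varpi_*T_{\bar S_i}$. The coordinates on $S_{i+1}$ and sequence (4.1) give
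$$0\to\varpi_*(T_{S_i}/\mathcal K_i)\to T_{S_{i+1}}\to\mathcal N_i\to0,\qquad\varpi^*\mathcal N_i\cong\mathrm{Fr}^*\mathcal K_i. \tag{4.2}$$
Both $\varpi_*$ and $\mathrm{Fr}^*$ multiply degrees by $p$. Hence $\deg T_{S_{i+1}}=p\deg T_{S_i}$. As $T_{S_0}$ is trivial on $\ell_0$, all these degrees are zero.

The map $dg_{i+1}$ is injective on the first term of (4.2). So $\mathcal K_{i+1}$ injects into $\mathcal N_i$. Next, $H^0(\mathcal K_0)=0$, because the tangent space of $M$ injects into $H^0(f^*T_Y)$. By induction, every summand of $\mathcal K_i$ has degree at most $-p^i$.

Let $r_i\le np^i$ be the rank of $dg_i$, and let $\kappa_i$ be the rank of $\mathcal K_i$. Then $r_0+\kappa_0=\dim M$, and (4.2) gives $r_{i+1}+\kappa_{i+1}=pr_i+\kappa_i$. Therefore $\kappa_e\ge\dim M-2np^e$ for every $e$.

The image of $dg_e$ has rank $r_e$ and degree $-\deg\mathcal K_e\ge p^e\kappa_e$. It is a subsheaf of $T_{Y_e}|_{\ell_e}\cong\bigoplus\mathcal O(a_i)^{\oplus p^e}$. We conclude that
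$$\dim M\le P_M(r_e/p^e)+2np^e. \tag{4.3}$$
It remains to bound $r_e$ from below.

**Step 3: Frobenius neighbourhoods.** Put $Q=p^{e+1}$. Let $\Phi:A\to Z$ be a morphism over a field $\Omega$, with $A$ smooth and geometrically irreducible, and let $L=\Omega(A)$. Define $\lambda(\Phi)$ to be the degree over $\Omega L^Q$ of the field generated over $\Omega L^Q$ by functions pulled back from $Z$.

Equivalently, $\lambda(\Phi)$ is the generic rank of
$$\Phi^{(Q)*}F_*\mathcal O_Z\to F_*\mathcal O_A,$$
where $F$ is the relative $Q$-power Frobenius. So $\lambda$ is unchanged by extending $\Omega$. Since $F_*\mathcal O_A$ is locally free, the rank of this map at any point is at most its generic rank. Consequently $\lambda(\Phi\psi)\le\lambda(\Phi)$ for every morphism $\psi:A'\to A$ with $A'$ smooth and geometrically irreducible.

Let $k=p^j$ with $j>e$, and let $\mathrm{jet}_k$ be the map sending $f\in M$ to its $k$-jet at $0$. We claim that
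$$\lambda(\mathrm{jet}_k)\le Q^{\,kr_e/p^e}. \tag{4.4}$$

Put $L_i=\mathsf F_i(M_i)(t)$. At the generic point of $S_i$, we can choose the coordinates $(z,w)$ so that:

- the $z$'s are pulled back from $Y_i\times\mathbb P^1$;
- each $w$ is a $p^i$-th power in $L_i\otimes_{\mathsf F_i}\mathsf F_0$.

The first choice is possible by the definition of $\mathcal K_i$. The second follows by induction. The components of the $z$'s are killed by $\mathcal K_{i+1}$, so the next $w$'s can be chosen among the functions $w^p$.

The evaluation map $M_j\times\mathbb P^1\to Y_j$ factors generically through the Weil restriction of $\bar S_e$ to $\mathsf F_j$. This restriction has two kinds of étale coordinates: the $kr_e/p^e$ components of the $z$'s, and the components of the $w^p$'s. Each $w^p$ has the form $(\sum u^av_a)^Q$ with $v_a\in L_j$. So its components lie in $\mathsf F_jL_j^Q$.

Every function pulled back from $Y_j$ is separably algebraic over the field generated by $\mathsf F_j(t)$ and these coordinates. It therefore lies in the field generated over $\mathsf F_j(t)L_j^Q$ by the components of the $z$'s, since $L_j$ is purely inseparable over that field. Thus evaluation at the generic parameter $t$ satisfies $\lambda\le Q^{kr_e/p^e}$.

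Over an algebraic closure of $\mathsf F_j(t)$, this evaluation is the map from $k$-jets of $M$ to $k$-jets of $Y$ induced by $f\mapsto f(t)$. Precompose it with the map sending $f$ to the jet $f(\,\cdot+\epsilon)$ in $M$, where $\epsilon^k=0$. The composite takes the $k$-jet of $f$ at $t$. By translation invariance it has the same $\lambda$ as $\mathrm{jet}_k$. This proves (4.4).

**Step 4: Bézout.** Fix an embedding of $Y$ in projective space. Write $f=(x_0(t):x_1(t):\cdots)$, normalized by $x_0(0)=1$. The jet coordinates are the coefficients of the series $y_\alpha$ defined by $x_0y_\alpha\equiv x_\alpha\pmod{t^k}$.

The closure of the graph of $\mathrm{jet}_k$ is an irreducible component of an affine algebraic set in $O(m+k)$ variables. This set is defined by equations of degree bounded in terms of $Y$. By Bézout's inequality [He], the graph has degree at most $p^{c(m+k)}$, with $c$ independent of $\nu$, $k$ and $e$.

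Choose $j_M(k)$ algebraically independent jet coordinates. Extend them, using other coordinates on the graph, to a transcendence basis of $L=\Bbbk(M)$. The degree of $L$ over the field generated by this basis is at most $p^{c(m+k)}$. Now adjoin to $L^Q$ first the chosen jet coordinates and then the rest of the basis. We obtain
$$Q^{\dim M}=[L:L^Q]\le\lambda(\mathrm{jet}_k)\cdot Q^{\dim M-j_M(k)}\cdot p^{c(m+k)}.$$
Together with (4.4), this gives
$$\frac{r_e}{p^e}\ge\frac{j_M(k)}k-\frac{c(m+k)}{(e+1)k}. \tag{4.5}$$

Take $\theta$ from (2.1) for $\eta=\varepsilon/2$. Let $k$ be the power of $p$ in $(\theta m/p,\theta m]$. Fix $e$, independently of $\nu$, so large that the last term of (4.5) is at most $\varepsilon/2$. For large $\nu$ we have $k>p^e$, $r_e/p^e\ge\rho-\varepsilon$ and $2np^e\le\varepsilon m$. Now apply (4.3). ∎

## 5. Proof of Theorem C

We may assume $D\ge1$. In the notation of Section 2, the hypothesis is $\iota\ge D^2+2$. Let $Y$ be the $D$-fold fibre product over $X$ of the bundle of lines in $E$. It is smooth of dimension $(D+1)(r-1)$.

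A map $g:\mathbb P^1\to Y$ consists of a map $f:\mathbb P^1\to X$ of degree $\delta$, together with line subbundles
$$L_i=\mathcal O(\delta-\xi_i)\subset f^*E,\qquad i=1,\dots,D.$$
Here $\xi_i$ is the degree of the corresponding map to $\mathbb P^N$. The relative tangent bundles are $\mathcal Hom(L_i,f^*E/L_i)$, so
$$-K_Y\cdot g=(\iota-D^2)\delta+r\sum_i\xi_i. \tag{5.1}$$

**Step 1: families on $Y$ with positive $L_i$.** Let $\varphi:B\to X$ be a $\Bbbk$-linear Frobenius cover with $\varphi^*\mathcal O(1)=\mathcal O_B(p^a)$. Put $\tau=p^{-a}$, and normalize degrees on $B$ so that $\deg\varphi^*\mathcal O(1)=1$. By Lemma 2.3, we may choose $a$ so that $\tau\le1/(D+1)$ and $\varphi^*E\otimes\mathcal O_B(-1)$ is positive.

Define
$$\mathcal W\subset\big(V\otimes\mathcal O_B(p^a)\big)\oplus\big(V\otimes\mathcal O_B(p^a-1)\big)^{\oplus D}$$
by the equations $F_j(x)=0$ and $\nabla F_j(x)\cdot y_i=0$. Let $\sigma$ be the section where $x$ is tautological and all $y_i$ vanish. The relative tangent bundle along $\sigma$ is
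$$\varphi^*E\oplus\big(\varphi^*E\otimes\mathcal O_B(-1)\big)^{\oplus D}.$$
It is positive, of rank $(D+1)r$ and degree $\iota-D^2+rD(1-\tau)$.

Apply Proposition 3.1 with $\pi$ the identity and $\varepsilon=\tau/4$. Put $m'=(1-\tau)m$. We obtain polynomial vectors $x(t)$ and $y_i(t)$, of degrees at most $m$ and $m'$ respectively. By (c), all the $y_i$ are nonzero for large $m$. Removing a common factor from each vector gives a map $g$ to $Y$ with $\delta\le m$ and $\xi_i\le m'$. Let $M_Y$ be a family containing $g$.

The $k$-jet of $g$ determines that of $(x,y_1,\dots,y_D)$ up to $D+1$ scalar series modulo $t^k$. By (c), the sequence $M_Y$ therefore has jet rank at least $\dim Y$.

The removed factors have degrees at most $m-\delta$ and $m'-\xi_i$. So (b) gives
$$(\iota-D^2)m+rDm'-\varepsilon m\le\dim M_Y+(m-\delta)+\sum_i(m'-\xi_i)+O(1).$$
Bound $\dim M_Y$ using Theorem 4.1 and (5.1). The result is
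$$(\iota-D^2-1)(m-\delta)+(r-1)\sum_i(m'-\xi_i)\le\varepsilon m+o(m).$$
Both terms on the left are nonnegative, and $\iota-D^2-1\ge1$. Hence $m-\delta\le\tau m/2$ for large $m$. In particular,
$$\delta\ge m/2,\qquad\deg L_i=\delta-\xi_i\ge\tau m/2. \tag{5.2}$$

**Step 2: a gap in the splitting type.** Suppose that $X$ is not SRC. Let $M_X$ be a family on $X$ containing the image of $M_Y$, and let $f$ be its generic member. Write $f^*E=\bigoplus\mathcal O(b_i)$. Then
$$b_i\le\delta,\qquad\sum(\delta-b_i)=D\delta,\qquad\min b_i\le0.$$
The last inequality holds because the quotient $f^*T_X$ is not ample.

Put $\beta=\tau m/(2r+2)$. Some open subinterval of $(0,\tau m/2)$ of length $\beta$ contains none of the $b_i$. Let $E^+\subset f^*E$ be the sum of the summands above this interval, and put $E^-=f^*E/E^+$.

Every summand of $E^-$ has degree less than $\tau m/2\le\tau\delta$. So $s=\operatorname{rank}E^-$ satisfies $s(1-\tau)<D$. Thus
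$$1\le s\le D,\qquad\deg E^-<s\tau m/2. \tag{5.3}$$
Passing to a subsequence, assume that $s$ is constant.

Fix a power $q$ of $p$ such that $q\beta\ge Dm$. This condition does not depend on $m$. Write $(\cdot)^{(q)}$ for pullback by the absolute $q$-power Frobenius. Let $W\to X$ be the Grassmann bundle of corank $s$ subspaces of $E^{(q)}$. The pair $(f,(E^+)^{(q)})$ is a map to $W$ of degree $O(m)$. Let $M_W$ be a family containing it. Then
$$\dim M_W\ge\dim M_X\ge\iota\delta. \tag{5.4}$$

Along this map, the relative tangent bundle $\mathcal Hom(E^+,E^-)^{(q)}$ has all summands of degree at most $-q\beta$. The bundle $f^*T_X$ has degree $\iota\delta$, and all its summands have degree at least $-Dm\ge-q\beta$. Consider a rank $x$ subsheaf of the pullback of $T_W$, whose intersection with the relative tangent bundle has rank $v$. Its degree is at most
$$-vq\beta+\iota\delta+(n-x+v)q\beta.$$
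The polygon of the generic member of $M_W$ lies below that of any specialization. Therefore
$$P_{M_W}(x)\le\iota\delta-(x-n)q\beta. \tag{5.5}$$

**Step 3: the sequence $M_W$ has jet rank at least $n+1/q$.** Let $(f_0,L_1,\dots,L_D)$ be the generic member of $M_Y$. Specialize $f$ to $f_0$ over a discrete valuation ring, enlarging the field of definition $\Omega$ of $f_0$ as necessary.

The subbundle $E^+$ extends to a saturated subsheaf over this ring. Let $E_0^+\subset f_0^*E$ be the saturation of its special fibre. Then $\deg E_0^+\ge\deg E^+$. By (5.2) and (5.3), the map
$$L_1\oplus\dots\oplus L_s\to f_0^*E/E_0^+$$
has zero determinant.

The extended subsheaf is a subbundle outside finitely many points of the special fibre. Take jets at a point of $\mathbb A^1(\Bbbk)$ avoiding them. By translation invariance we may call this point $0$. The $k$-jet of $(f_0,(E_0^+)^{(q)})$ is then a specialization of $k$-jets of members of $M_W$.

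Take $k=qk'$. This jet determines the $k'$-jet of $E_0^+$ up to a purely inseparable extension. Hence
$$j_{M_W}(k)\ge\operatorname{trdeg}_\Bbbk\big(f_0\bmod t^k,\ E_0^+\bmod t^{k'}\big). \tag{5.6}$$

Choose generators $e_i$ of the $L_i$ over $\Omega[[t]]$. The images of $e_1,\dots,e_s$ modulo $E_0^+$ satisfy a linear relation in which some coefficient is a unit. After reordering, $e_1$ is an $\Omega[[t]]$-linear combination of $e_2,\dots,e_s$ and a basis of $E_0^+$. These are $r-1$ vectors. Since $e_1$ is nonzero modulo $t$, we may rescale it so that one coefficient is $1$.

It follows that, given the data on the right of (5.6), the $k'$-jets of all the $L_i$ depend on at most $(D(r-1)-1)k'$ parameters. On the other hand, apply (2.1) to $M_Y$. For $k\le\theta m$ it gives
$$\operatorname{trdeg}_\Bbbk\big(f_0\bmod t^k,\ (L_i\bmod t^{k'})_i\big)\ge nk+D(r-1)k'-\eta k.$$
Combining these estimates yields $j_{M_W}(k)\ge(n+1/q-\eta)k$ for multiples $k\le\theta m$ of $q$. This proves the assertion.

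**Conclusion.** For every $\varepsilon'>0$, Theorem 4.1 and (5.5) give, for large $m$,
$$\dim M_W\le\iota\delta-\beta+\varepsilon'(q\beta+m).$$
The numbers $q$ and $\beta/m>0$ are fixed. For small $\varepsilon'$ this contradicts (5.4). Hence $X$ is SRC. ∎

## 6. Proof of Theorem D

A very free curve on a smooth hyperplane section is very free on the hypersurface, because the normal bundle is ample. So we may assume $N=q+1$. For $q=2$ we have a smooth cubic surface, which is rational. Assume $q\ge3$.

By Tian [Ti], a smooth Fano hypersurface of dimension at least three is SRC if it contains a free rational curve. It therefore suffices to find a nonconstant $f$ with $f^*E$ globally generated.

For $v,x\in V=\Bbbk^{q+2}$, put $\langle v,x\rangle=\sum v_i^qx_i$. Then $X=\{\langle x,x\rangle=0\}$ has dimension $q$, and $\omega_X^{-1}=\mathcal O(1)$. Consider the variety of flags
$$W=\{\,[x]\subset\Lambda\subset V:\ \dim\Lambda=2,\ \langle v,x\rangle=0\text{ for all }v\in\Lambda\,\}.$$
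In a local frame $x,v$ of $\Lambda$, the equations of $W$ have differentials $\langle x,dx\rangle$ and $\langle v,dx\rangle$. These are independent. The fibres of $W\to X$ are set-theoretically projective spaces of dimension $q-1$. So $W$ is smooth and irreducible of dimension $2q-1$.

For a rational curve $g$ in $W$, let $\mathcal O(-\delta)$ be the tautological line, and write $\Lambda/\mathcal O(-\delta)=\mathcal O(-e)$. The tangent bundle of the flag variety has degree $(q+3)\delta+(q+1)e$ on $g$. The normal bundle $(\Lambda^{(q)})^\vee(\delta)$ of $W$ has degree $(q+2)\delta+qe$. Thus
$$-K_W\cdot g=\delta+e. \tag{6.1}$$

**Lifting curves to $W$.** By Lemma 2.3 and (3.4), there is a sequence of families $M$ on $X$ of jet rank at least $q$. Their degrees $\delta$ are comparable to $m$, because $j_M(k)\le(q+2)(\delta+1)$ for all $k$.

Let $f=[x(t)]$ be the generic member, over an algebraically closed field $\Omega$. As in [Sh2, Ch], write
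$$x(t)=\sum_{a=0}^{q-1}t^az_a(t)^{(q)},$$
where the $z_a$ are polynomial vectors of degree at most $\delta/q$, and $(q)$ raises each coordinate to the $q$-th power.

By (2.1), the $q$-jet of $f$ is generic for large $\nu$. Modulo $t^q$, the equation of $X$ says only that $\langle x(0),x(t)\rangle=0$. So the first $q$ coefficient vectors of $x$ are linearly independent. Hence the $z_a$ are linearly independent over $\Omega(t)$.

Let $\mathcal Z\subset V\otimes\mathcal O$ be the rank $q$ subbundle they generically span. Let $\Lambda=\mathcal Z^\perp$ for the standard dot product. We have
$$\langle v,x\rangle=\sum_at^a(v\cdot z_a)^q,$$
and $1,t,\dots,t^{q-1}$ are linearly independent over $\Omega(t)^q$. So $\Lambda$ consists exactly of the vectors $v$ with $\langle v,x\rangle=0$. In particular it contains $x$, and $(x,\Lambda)$ is a curve in $W$. Since $-\delta\le\deg\mathcal Z=\deg\Lambda\le0$, this curve has degree $O(m)$. Let $M_W$ be a family containing it. Then $\dim M_W\ge\dim M\ge\delta$.

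**Estimating $e$.** Normalize one coordinate of $x$ to be $1$ near $t=0$. The vector $x$ lies in $(\Lambda^{(q)})^\perp$. This is a direct summand of rank $q$, which is determined modulo $t^{qk}$ by $\Lambda$ modulo $t^k$.

So, given the $k$-jet of $(x,\Lambda)$, the $qk$-jet of $x$ is determined by $q-1$ coordinates, each with $qk-k$ unknown coefficients. For $qk\le\theta m$ we get
$$j_{M_W}(k)\ge j_M(qk)-(q-1)^2k\ge(2q-1-q\eta)k.$$
The sequence $M_W$ therefore has jet rank at least $\dim W$. Theorem 4.1 and (6.1) give $\delta\le\delta+e+o(\delta)$. Hence
$$\delta+qe>0\qquad\text{for large }\nu. \tag{6.2}$$

**Freeness.** We have $f^*E=(x^\perp)^{(q)}(\delta)$ and $x^\perp/\mathcal Z\cong\mathcal O(e)$. This gives an exact sequence
$$0\to\mathcal Z^{(q)}(\delta)\to f^*E\to\mathcal O(\delta+qe)\to0 .$$
Write $\mathcal Z=\bigoplus\mathcal O(-b_i)$, and let $c_{a,i}$ be the coordinates of $z_a$ in this splitting. The vector $x$ is a global section of
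$$\mathcal Z^{(q)}(\delta)=\bigoplus\mathcal O(\delta-qb_i).$$
Its $i$-th component is $\sum_at^ac_{a,i}^q$. This is nonzero, because the matrix $(c_{a,i})$ is invertible over $\Omega(t)$. So $\delta-qb_i\ge0$ for all $i$.

Together with (6.2), this shows that $f^*E$ is globally generated. Thus the general member of $M$ is free, and $X$ is SRC. ∎

## References

[BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.

[BMR] R. Beheshti, S. Mukhopadhyay, E. Riedl, *Separable rational connectedness and $k$-plane sections of hypersurfaces*, arXiv:2512.15903.

[Ch] R. Cheng, *Free curves in Fano hypersurfaces must have high degree*, arXiv:2404.17341.

[CT] J.-C. Chen, H.-H. Tseng, *On rational curves relative to a divisor*, arXiv:2611.05809.

[CZ] Q. Chen, Y. Zhu, *Very free curves on Fano complete intersections*, Algebr. Geom. 1 (2014), 558–572.

[De] P. Deligne, *Cohomologie des intersections complètes*, SGA 7 II, Exposé XI.

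[Dem] J.-P. Demailly, *Holomorphic Morse inequalities and the Green–Griffiths–Lang conjecture*, Pure Appl. Math. Q. 7 (2011).

[DGG] B. Dong, G. Gao, B. Guo, Z. Sun, B. Wu, S.-Y. Xie, *Constructing rational curves via jets on projective varieties with non-nef canonical bundle*, arXiv:2609.28465.

[Ek] T. Ekedahl, *Foliations and inseparable morphisms*, Proc. Sympos. Pure Math. 46, Part 2 (1987).

[He] J. Heintz, *Definability and fast quantifier elimination in algebraically closed fields*, Theoret. Comput. Sci. 24 (1983).

[JLR] E. Jovinelly, B. Lehmann, E. Riedl, *Globally $F$-regular varieties are rationally chain connected*, arXiv:2611.25068.

[Ko] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[La] A. Langer, *Semistable sheaves in positive characteristic*, Ann. of Math. 159 (2004), 251–276.

[LT] B. Lehmann, S. Tanimoto, *Geometric Manin's conjecture in characteristic $p$*, arXiv:2601.09227.

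[MR] V. B. Mehta, A. Ramanathan, *Homogeneous bundles in characteristic $p$*, Lecture Notes in Math. 997 (1983).

[Sh1] M. Shen, *Foliations and rational connectedness in positive characteristic*, J. Algebraic Geom. 19 (2010), 531–553.

[Sh2] M. Shen, *Rational curves on Fermat hypersurfaces*, arXiv:1111.5657.

[ST] J. Starr, Z. Tian, *Separable rational connectedness and weak approximation in positive characteristic*, arXiv:1907.07041.

[STZ] J. Starr, Z. Tian, R. Zong, *Weak approximation for Fano complete intersections in positive characteristic*, Ann. Inst. Fourier 72 (2022).

[Ti] Z. Tian, *Separable rational connectedness and stability*, Contemp. Math. 654 (2015); arXiv:1312.4238.

[WW] J. Waldron, J. Witaszek, *An irregular smooth Fano fourfold in positive characteristic*, arXiv:2609.29924.

[Zha] S. Zhang, *Positive line bundles on arithmetic varieties*, J. Amer. Math. Soc. 8 (1995).

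[Zhu] Y. Zhu, *Fano hypersurfaces in positive characteristic*, arXiv:1111.2964.
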